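\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\ev}{ev}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
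\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}

\begin{document}
\title{Wheel conditions, branching rules and Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field and let $m>n\geq 0$. We determine, on every pair of Bernstein components, the Rankin-Selberg functor from smooth representations of $GL(m,F)$ to those of $GL(n,F)$. It is the tensor product with an explicit Hecke algebra bimodule, an ideal of Laurent polynomials defined by wheel conditions. For $m=n+1$ the functor is restriction, and for $n=0$ the bimodule is the Gelfand-Graev module of Chan and Savin. As a consequence, we describe the restriction of every generic, and more generally every standard, representation at every central character. This removes the local niceness hypothesis from a theorem of Chan and Savin.

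There are two applications. We find the central characters and Bernstein components at which the restriction is projective, which answers a question of D.~Prasad. We also compute the exact projective dimension of the restriction of a generic representation at each central character.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $F$ be a $p$-adic field and $G_n=GL(n,F)$. The Bernstein-Zelevinsky filtration \cite{BZ} presents the restriction of a representation of $G_{n+1}$ to $G_n$ as an iterated extension, but it does not identify the extensions. Chan and Savin studied the restriction through Hecke algebras. They showed that the Iwahori component of the Gelfand-Graev representation is induced from the sign character of the finite Hecke algebra \cite[Theorem 1.1]{CS16}. They also showed that the restriction of a generic representation has this same structure near any central character at which it is \emph{locally nice}, that is, has no non-generic irreducible quotient \cite[Theorem 1.4]{CS16}. They left open the structure at the other central characters, and the determination of the locally nice ones.

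The first theorem has since been extended to all Bernstein components of $G_n$ \cite{CS19} and to other groups, see \cite{BS,OS,Luo}. For the pair $(G_{n+1},G_n)$, Prasad's Ext-vanishing conjecture was proved in \cite{CS21} and extended to standard representations in \cite{Ch23}. Chan classified the irreducible representations with projective restriction \cite{Ch21}, and determined the irreducible quotients of the restriction of any irreducible representation \cite{Ch22}. To our knowledge, however, there has been no general description of the restricted module itself when it is not projective. The goal of this paper is to give one, with no hypothesis on the representation, the central character or the Bernstein component.

\subsection{Main results}
Let $\nu=|\det|_F$, and let $\overline\psi$ be a non-trivial character of $F$. For $m>n\geq0$, let $Y\subset G_m$ be the unipotent radical of the standard parabolic subgroup of type $(n+1,1,\dots,1)$, with the character $\psi(y)=\overline\psi(y_{n+1,n+2}+\dots+y_{m-1,m})$. For a smooth representation $\pi$ of $G_m$, define a representation of $G_n$ by
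\[ R_n\pi=\nu^{-(m-n-1)/2}\otimes\pi_{Y,\psi}. \]
The functor $R_n$ is exact. It is restriction to $G_n$ if $m=n+1$, and $R_0\pi$ is the space $\Wh(\pi)$ of Whittaker coinvariants.

A Bernstein component $\ft$ of $G_n$ is given by a multiplicity $n_\rho$ for each inertial class $\rho$ of cuspidal representations. A functor $\bM_\ft$ identifies it with the category of modules over a Hecke algebra $\cH_\ft=\bigotimes_\rho\cH_{n_\rho}(q_\rho)$. For the Iwahori component, $\bM_\ft$ is the functor of Iwahori-fixed vectors. The module induced from the sign character is a ring $\cA_\ft$ of Laurent polynomials, with variables $z_1,\dots,z_{n_\rho}$ of class $\rho$ for each $\rho$. See Section \ref{s hecke} for details.

Let $\fs$ be a component of $G_m$, and denote its variables by $x_i$. A \emph{wheel} is a locus of one of the forms
\begin{equation}\label{eq wheel}
(z_j,x_i,z_{j'})=(t,q_\rho^{1/2}t,q_\rho t),\ \ j<j',\qquad (x_i,z_j,x_{i'})=(t,q_\rho^{1/2}t,q_\rho t),\ \ i<i',
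\end{equation}
where the three variables have the same class $\rho$, and $t$ and the other variables are free. Let $\cW_{\fs,\ft}\subset\cA_\fs\otimes\cA_\ft$ be the ideal of Laurent polynomials vanishing on all wheels. It is an $(\cH_\ft,\cH_\fs)$-bimodule.

\begin{theorem}[Theorem \ref{thm bimodule}]\label{intro bimodule}
For every smooth representation $\pi$ in the component $\fs$, there is a natural isomorphism of $\cH_\ft$-modules
\[ \bM_\ft(R_n\pi)\cong\cW_{\fs,\ft}\otimes_{\cH_\fs}\bM_\fs(\pi). \]
\end{theorem}

For $n=0$ there are no wheels, and the statement is the theorem of Chan and Savin on the Gelfand-Graev representation of $G_m$, which is an input to our proof. For $m=n+1$ and the Iwahori components, it identifies the bimodule $C_c(I_n\backslash G_{n+1}/I_{n+1})$, where $I_n$ and $I_{n+1}$ are Iwahori subgroups. Related Hecke modules have been studied by geometric methods, in the mirabolic setting in \cite{FGT} and for $GL_{2n}/Sp_{2n}$ in \cite{Sh}.

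For standard representations the tensor product can be computed. For a segment $\Delta=[\nu^a\rho,\nu^b\rho]$ put
\[ |\Delta|=b-a+1,\qquad \Delta^+=[\nu^{a-1/2}\rho,\nu^{b+1/2}\rho]. \]
In coordinates, a segment $\Sigma$ is a geometric progression with ratio $q_\rho$. Given $f\in\cA_\ft$, substitute $t\Sigma$ for variables $z_{j_1},\dots,z_{j_s}$ of class $\rho$ with $j_1<\dots<j_s$, and leave the other variables free. Let $\ord_\Sigma f$ be the order of vanishing at $t=1$, minimized over the choice of indices. It is $\infty$ if $|\Sigma|>n_\rho$.

\begin{theorem}[Theorem \ref{thm standard}]\label{intro standard}
Let $\pi$ be a standard representation of $G_m$ with segments $\Delta_1,\dots,\Delta_k$. Then
\[ \bM_\ft(R_n\pi)\cong\bigl\{f\in\cA_\ft:\ \ord_\Sigma f\geq\#\{i:\Delta_i^+\subset\Sigma\}\text{ for all segments }\Sigma\bigr\}. \]
If $\pi$ is irreducible and generic, only the conditions for $\Sigma=\Delta_1^+,\dots,\Delta_k^+$ are needed.
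\end{theorem}

This replaces \cite[Theorem 1.4]{CS16} by a global statement with no niceness hypothesis. It also shows exactly when that hypothesis holds.

\begin{corollary}[Corollary \ref{cor nice}]\label{intro nice}
Let $\pi$ be as in Theorem \ref{intro standard}, and let $\fc$ be a cuspidal support for $G_n$. Then $R_n\pi$ is projective at $\fc$ if and only if $\pi$ is locally nice at $\fc$, if and only if $\fc$ contains no $\Delta_i^+$. The $\ft$-component of $R_n\pi$ is projective if and only if $n_{\rho_i}\leq|\Delta_i|$ for all $i$, where $\rho_i$ is the class of $\Delta_i$.
\end{corollary}

The last assertion answers a question of Prasad \cite[Section 5]{Pr}. For generic representations it refines the classification in \cite{Ch21}, which concerns all components at once. Finally, we measure the failure of projectivity.

\begin{theorem}[Theorem \ref{thm pd}]\label{intro pd}
Let $\pi$ be irreducible and generic, with segments $\Delta_1,\dots,\Delta_k$. The largest $d$ such that $\Ext^d_{G_n}(R_n\pi,\sigma)\neq0$ for some irreducible $\sigma$ with cuspidal support $\fc$ is
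\[ \max\Bigl\{\sum_{i\in S}|\Delta_i|:\ S\subset\{1,\dots,k\},\ \sum_{i\in S}\Delta_i^+\leq\fc\text{ as multisets}\Bigr\}. \]
\end{theorem}

\subsection{}
The simultaneous use of left and right Bernstein-Zelevinsky filtrations is an idea of Chan and Savin \cite{CS21}. Here we apply it to a projective generator and obtain a depth estimate, which reduces Theorem \ref{intro bimodule} to a computation in codimension two. Wheel conditions, and the technique of specializing variables to geometric progressions, come from the theory of shuffle algebras \cite{FO,Ne}. Ordered wheel conditions for polynomial representations of Hecke algebras appear in \cite{Ka}.

We treat only general linear groups and complex coefficients. We do not obtain a closed formula for the individual Ext groups between arbitrary irreducible representations.

\section{Hecke algebras and the Gelfand-Graev representation}\label{s hecke}

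\subsection{Affine Hecke algebras}
Let $q>1$ and $\cA_n=\C[z_1^{\pm1},\dots,z_n^{\pm1}]$. Let $s_i$ exchange $z_i$ and $z_{i+1}$. The algebra $\cH_n(q)$ is generated by $\cA_n$ and elements $T_1,\dots,T_{n-1}$ that satisfy the braid relations, $(T_i-q)(T_i+1)=0$, and
\[ T_if-(s_if)T_i=(q-1)z_i\,\frac{f-s_if}{z_i-z_{i+1}}\qquad(f\in\cA_n). \]
Its center consists of the symmetric Laurent polynomials. The module induced from the sign character $T_i\mapsto-1$ is faithful. It is $\cA_n$, with
\begin{equation}\label{eq poly}
(T_i+1)\cdot f=(qz_i-z_{i+1})\,\frac{f-s_if}{z_i-z_{i+1}}.
\end{equation}
We call it the \emph{polynomial module}. Through the anti-involution that fixes all $T_i$ and $z_j$, it is also a right module.

\subsection{Bernstein components}
We write $\times$ for normalized induction from block upper triangular subgroups. Fix a representative $\rho$, a representation of $G_{d_\rho}$, in each inertial class of irreducible cuspidal representations. Let $q_\rho$ be the $f$-th power of the order of the residue field, where $f$ is the number of unramified characters fixing $\rho$. The twists of $\rho$ are then parametrized by $\C^\times$, by setting $\rho_a=\nu^s\rho$ for $a=q_\rho^s$. Let $\Pi_\rho$ be compactly induced from an irreducible constituent of $\rho|_{\ker\nu}$. Its endomorphism ring is $\C[z^{\pm1}]$, and we choose $z$ so that the fibre at $z=a$ is $\rho_a$.

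For a component $\ft=(n_\rho)$ of $G_n$, let $\Pi_\ft$ be the product of $n_\rho$ copies of each $\Pi_\rho$, with the classes in a fixed order. Put
\[ \cA_\ft=\bigotimes\cA_{n_\rho},\qquad\cH_\ft=\bigotimes\cH_{n_\rho}(q_\rho),\qquad W_\ft=\prod S_{n_\rho},\qquad\cZ_\ft=\cA_\ft^{W_\ft}. \]

\begin{theorem}[Bernstein; see \cite{He,Ro}]
The representation $\Pi_\ft$ is a projective generator of the component $\ft$, and the action of $\cA_\ft$ extends to an isomorphism $\cH_\ft\cong\mathrm{End}(\Pi_\ft)^{\mathrm{op}}$. The functor $\bM_\ft=\Hom_{G_n}(\Pi_\ft,-)$ is an equivalence from this component to $\cH_\ft$-modules. It takes parabolic induction to induction of modules.
\end{theorem}

By second adjointness, the $\cA_\ft$-module $\bM_\ft(\pi)$ is a cuspidal component of a Jacquet module of $\pi$. For a character $\C_a$ of $\cA_\ft$, the \emph{principal series} $\pi(a)=\Pi_\ft\otimes_{\cA_\ft}\C_a$ is the product of the corresponding cuspidal representations. Let $\pi^-(a)$ be the product in the reverse order. Frobenius reciprocity gives
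\begin{equation}\label{eq frob}
\Ext^i_{G_n}(\pi,\pi^-(a))\cong\Ext^i_{\cA_\ft}(\bM_\ft(\pi),\C_a).
\end{equation}
Cuspidal supports in $\ft$ correspond to maximal ideals of $\cZ_\ft$. To localize at a cuspidal support means to localize at that ideal.

We identify a segment of class $\rho$ with a progression $\Delta=(c,q_\rho c,\dots,q_\rho^{s-1}c)$. The generalized Steinberg representation $\St(\Delta)$ is the irreducible quotient of $\rho_c\times\dots\times\rho_{q_\rho^{s-1}c}$. Its module is one-dimensional, of weight $\Delta$.

\subsection{The Gelfand-Graev representation}
Let $\Gamma_n$ be the Gelfand-Graev representation of $G_n$. The following is due to Chan and Savin \cite{CS16,CS19}. We include the short argument because our normalization matters later.

\begin{proposition}\label{prop gg}
The left $\cH_\ft$-module $\bM_\ft(\Gamma_n)$ and the right $\cH_\ft$-module $\Wh(\Pi_\ft)$ are isomorphic to the polynomial module $\cA_\ft$.
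\end{proposition}

\begin{proof}
Both are free of rank one over $\cA_\ft$, the first by \cite{BH} and the second by the Leibniz rule for derivatives. Both have a one-dimensional quotient on which $z_{i+1}=qz_i$ within each class, where $q=q_\rho$, because generalized Steinberg representations are generic. Let $\epsilon$ generate a module with these two properties.

The element $\phi_i=(z_i-z_{i+1})T_i-(q-1)z_i$ acts on the polynomial module as $(z_{i+1}-qz_i)s_i$. Hence $\phi_if=(s_if)\phi_i$ and $\phi_i^2=(z_{i+1}-qz_i)(z_i-qz_{i+1})$. Since $\phi_i$ kills the one-dimensional quotient, unique factorization gives $\phi_i\epsilon=c_i(z_{i+1}-qz_i)\epsilon$ for a unit $c_i$. The $c_i$ define a cocycle of $W_\ft$ in $\cA_\ft^\times$. A permutation lattice has trivial $H^1$, so after multiplying $\epsilon$ by a monomial we may assume the $c_i$ are constants. Reduction modulo $z_i-z_{i+1}$ gives $c_i=1$. Thus $T_i\epsilon=-\epsilon$.
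\end{proof}

\section{Wheel conditions}\label{s wheel}

In this section there is a single class, with parameter $q=v^2$, and $m,n\geq0$ are arbitrary numbers of variables. Let $\cA_{m,n}$ be the ring of Laurent polynomials in $x_1,\dots,x_m,z_1,\dots,z_n$, and let $\cW_{m,n}$ be the ideal of the wheels \eqref{eq wheel}. For general components, $\cW_{\fs,\ft}=\bigotimes_\rho\cW_{m_\rho,n_\rho}$.

\begin{lemma}
The ideal $\cW_{m,n}$ is stable under $\cH_m(q)$ and $\cH_n(q)$.
\end{lemma}

\begin{proof}
Fix a wheel and $i$. Either $qz_i-z_{i+1}$ vanishes on the wheel, or $s_i$ carries it to a wheel. Also $z_i-z_{i+1}$ is not identically zero on it. So the right side of \eqref{eq poly} vanishes on the wheel for $f\in\cW_{m,n}$. The same argument applies to the $x_i$.
\end{proof}

\subsection{An interpolation filtration}
Let $n\geq1$ and $\ell_i=x_i-vz_1$. For $0\leq p\leq m$, let $\cW^p$ consist of the elements of $\cW_{m,n}$ divisible by $\ell_{p+1}\cdots\ell_m$. Thus $\cW^m=\cW_{m,n}$. For $p\geq1$ and $f\in\cW^p$ put
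\[ r_p(f)=\frac{f}{\ell_{p+1}\cdots\ell_m}\bigg|_{z_1=v^{-1}x_p},\qquad c_p=\prod_{i<p}(x_p-qx_i)\prod_{j>1}(z_j-vx_p). \]

\begin{lemma}\label{lem filtration}
\begin{enumerate}
\item $\cW^0=\ell_1\cdots\ell_m\,\cW_{m,n-1}[z_1^{\pm1}]$, where $\cW_{m,n-1}$ is formed in the variables other than $z_1$.
\item The map $r_p$ has kernel $\cW^{p-1}$ and image $c_p\,\cW_{m-1,n-1}[x_p^{\pm1}]$, where $\cW_{m-1,n-1}$ is formed in the variables other than $x_p$ and $z_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On each wheel involving $z_1$ some $\ell_i$ vanishes. On the other wheels no $\ell_i$ vanishes identically.

(2) The kernel is clear. Let $f\in\cW^p$ and $g=f/(\ell_{p+1}\cdots\ell_m)$. Then $g$ vanishes on the wheels $(x_i,z_1,x_p)$ with $i<p$ and $(z_1,x_p,z_j)$ with $j>1$, so $c_p$ divides $r_p(f)$. It also vanishes on the wheels involving neither $x_p$ nor $z_1$, and $c_p$ is not identically zero on these. This gives one inclusion.

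For the other, let $h\in\cW_{m-1,n-1}[x_1^{\pm1}]$. The product $\ell_2\cdots\ell_m\,c_1$ vanishes on every wheel involving $x_1$ or $z_1$. Hence $\ell_2\cdots\ell_m\,c_1h$ lies in $\cW^1$, and its image under $r_1$ is $c_1h$. This settles $p=1$. Now let $p<m$, let $f$ and $g$ be as above, and let $T_p$ and $s_p$ act on the $x_i$. Then
\[ (T_p+1)f=\ell_{p+2}\cdots\ell_m\,(qx_p-x_{p+1})\,\frac{\ell_{p+1}g-\ell_p\,s_pg}{x_p-x_{p+1}}\in\cW^{p+1}. \]
At $z_1=v^{-1}x_{p+1}$ we have $\ell_{p+1}=0$ and $\ell_p=x_p-x_{p+1}$. Therefore
\[ r_{p+1}((T_p+1)f)=(x_{p+1}-qx_p)\,s_p(r_pf). \]
Since $(x_{p+1}-qx_p)\,s_pc_p=c_{p+1}$, the claim follows by induction on $p$.
\end{proof}

\subsection{Evaluation}
For $a\in(\C^\times)^m$, let $\ev_a:\cA_{m,n}\to\cA_n$ be the substitution $x=a$.

\begin{lemma}\label{lem injective}
If $a_p\neq qa_i$ for all $i<p$, then $\ev_a$ induces an injection $\cW_{m,n}\otimes_{\cA_m}\C_a\to\cA_n$.
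\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\mathfrak a\subset\cA_m$ be the ideal of $a$, and let $f\in\cW^p$ satisfy $\ev_af=0$. Suppose $p\geq1$, and write $r_p(f)=c_ph$. Since $\ev_a\ell_i\neq0$ and $\ev_ac_p\neq0$, we have $\ev_ah=0$. By induction, $h\in\mathfrak a\,\cW_{m-1,n-1}[x_p^{\pm1}]$. The map $r_p$ is $\cA_m$-linear, so Lemma \ref{lem filtration}(2) gives $f\in\mathfrak a\cW^p+\cW^{p-1}$. We are thus reduced to $p=0$, where Lemma \ref{lem filtration}(1) and induction give $f\in\mathfrak a\cW^0$.
\end{proof}

\section{Bernstein-Zelevinsky filtrations and the Rankin-Selberg bimodule}

\subsection{Left and right filtrations}
Let $m>n\geq0$ again be the sizes of the groups, and put $e=m-n-1$. In the notation of \cite{BZ}, $R_n\pi$ is the restriction to $G_n$ of the mirabolic representation $(\Phi^-)^e\pi$. By \cite[3.5]{BZ} it has a functorial filtration with layers
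\begin{equation}\label{eq bz}
\nu^{1/2}\pi^{(m-k)}\times\Gamma_{n-k},\qquad k=0,1,\dots,n,
\end{equation}
listed from the bottom. The bottom layer is $\Wh(\pi)\otimes\Gamma_n$.

Let $\theta(g)={}^tg^{-1}$. The next lemma is the root exchange that underlies the functional equation of \cite{JPSS}. It is trivial for $e=0$.

\begin{lemma}\label{lem theta}
There is a natural isomorphism $R_n\pi\cong\theta R_n(\theta\pi)$.
\end{lemma}

\begin{proof}
Write $F^m=F^n\oplus L_0\oplus\dots\oplus L_e$, where the $L_i$ are the coordinate lines. Let $Y_j$ be the unipotent radical attached to the ordered decomposition
\[ L_0,\ \dots,\ L_{j-1},\ F^n\oplus L_j,\ L_{j+1},\ \dots,\ L_e. \]
Define $\psi$ on $Y_j$ by the sum of the entries in $\Hom(L_{i+1},L_i)$. Then $Y_0=Y$. Conjugation by a signed permutation reversing the $L_i$ gives $\theta R_n(\theta\pi)\cong\nu^{e/2}\pi_{Y_e,\psi}$. So it suffices to prove $\pi_{Y_j,\psi}\cong\nu\,\pi_{Y_{j+1},\psi}$.

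Let $C=Y_j\cap Y_{j+1}$, $X=\Hom(L_{j+1},F^n)$ and $X'=\Hom(F^n,L_j)$, so that $Y_j=CX$ and $Y_{j+1}=CX'$. The groups $X$ and $X'$ normalize $(C,\psi)$, and $\psi$ of the commutator is a perfect pairing between them. By the Stone-von Neumann theorem, $\pi_{C,\psi}\cong C_c^\infty(X)\otimes E$, naturally in $\pi$, for a representation $E$ of $G_n$. Here $X$ acts by translations, $X'$ by characters, and $G_n$ acts on $C_c^\infty(X)$ by $\varphi(x)\mapsto\varphi(g^{-1}x)$. The $X$-coinvariants are given by integration and equal $\nu E$. The $X'$-coinvariants are given by evaluation at $0$ and equal $E$.
\end{proof}

Fix components $\fs$ of $G_m$ and $\ft$ of $G_n$. Put $A=\cA_\fs\otimes\cA_\ft$, $W=W_\fs\times W_\ft$ and
\[ \cM=\bM_\ft(R_n\Pi_\fs). \]
This is an $(\cH_\ft,\cH_\fs)$-bimodule, and in particular an $A$-module. The functor $\bM_\ft R_n$ is exact and commutes with direct sums, so
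\begin{equation}\label{eq watts}
\bM_\ft(R_n\pi)\cong\cM\otimes_{\cH_\fs}\bM_\fs(\pi)
\end{equation}
naturally for $\pi$ in $\fs$.

An \emph{edge} is a pair $(x_i,z_j)$ of variables of the same class $\rho$. It has two equations $l^\pm=z_j-q_\rho^{\pm1/2}x_i$. A \emph{matching} $\mu$ is a set of pairwise disjoint edges. Let $\fp_\mu^\pm\subset A$ be generated by the equations $l^\pm$ of the edges of $\mu$.

\begin{proposition}\label{prop two filtrations}
For each sign, $\cM$ has an $A$-module filtration whose subquotients are the $A/\fp_\mu^\pm$, one for each matching $\mu$, with the empty matching at the bottom. For the sign $+$, the bottom piece $\cM_0$ is a sub-bimodule isomorphic to the polynomial bimodule $A$.
\end{proposition}

\begin{proof}
Apply \eqref{eq bz} to $\Pi_\fs$. The assertion about $\cM_0$ is Proposition \ref{prop gg}. The only non-zero derivatives of $\Pi_\rho$ are $\Pi_\rho$ itself and $\Wh(\Pi_\rho)\cong\C[x^{\pm1}]$. By the Leibniz rule \cite[4.14]{BZ}, $\Pi_\fs^{(m-k)}$ therefore has an $\cA_\fs$-stable filtration with subquotients $\Pi_S\otimes\C[x_i^{\pm1}:i\notin S]$. Here $S$ runs over the sets of factors of $\Pi_\fs$ of total degree $k$, and $\Pi_S$ is the product of those factors.

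The geometric lemma \cite[2.12]{BZ} filters $\bM_\ft(\nu^{1/2}\Pi_S\times\Gamma_{n-k})$, with one subquotient for each class-preserving injection of $S$ into the set of variables $z_j$. If $x_i$ is sent to $z_j$, the corresponding factor contributes
\[ \Hom(\Pi_\rho,\nu^{1/2}\Pi_\rho)=\C[x_i^{\pm1},z_j^{\pm1}]/(z_j-q_\rho^{1/2}x_i). \]
By Proposition \ref{prop gg}, $\Gamma_{n-k}$ contributes the Laurent polynomials in the remaining $z_j$. This proves the case of the sign $+$.

For the sign $-$, apply \eqref{eq bz} and the Leibniz rule to $\theta\Pi_\fs$, and use Lemma \ref{lem theta}. The involution $\theta$ reverses products, inverts $\nu$ and preserves $\Gamma_{n-k}$. So $\nu^{1/2}\Pi_S\times\Gamma_{n-k}$ is replaced by $\Gamma_{n-k}\times\nu^{-1/2}\Pi_S$, and the rest of the argument is unchanged.
\end{proof}

\subsection{The bimodule}
We need the following multiplicity one theorem.

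\begin{theorem}[\cite{AGRS} for $m=n+1$; {\cite[Theorem C]{ChS}} in general]\label{thm mult one}
If $\pi$ and $\sigma$ are irreducible representations of $G_m$ and $G_n$, then $\dim\Hom_{G_n}(R_n\pi,\sigma)\leq1$.
\end{theorem}

\begin{theorem}\label{thm bimodule}
The bimodules $\cM$ and $\cW_{\fs,\ft}$ are isomorphic. Hence $\bM_\ft(R_n\pi)\cong\cW_{\fs,\ft}\otimes_{\cH_\fs}\bM_\fs(\pi)$, naturally for $\pi$ in $\fs$.
\end{theorem}

\begin{proof}
By \eqref{eq watts} it suffices to prove the first assertion. Note that $A$ is a regular unique factorization domain and that $\cM$ is finitely generated over it.

\smallskip
{\it Step 1: For every prime $\fp$ of $A$,}
\begin{equation}\label{eq depth}
2\pd_{A_\fp}\cM_\fp\leq\operatorname{ht}\fp.
\end{equation}
Choose matchings $\mu$ and $\mu'$ of largest size with $\fp_\mu^+\subset\fp$ and $\fp_{\mu'}^-\subset\fp$. Each $\fp^\pm_\mu$ is generated by a regular sequence, so Proposition \ref{prop two filtrations} gives $\pd\cM_\fp\leq\min(|\mu|,|\mu'|)$. Consider the graph on the variables with edge set $\mu\sqcup\mu'$. A cycle, possibly of length two, would alternate between $\mu$ and $\mu'$. Its equations would force a positive power of $q_\rho$ to equal $1$ modulo $\fp$, which is impossible. So the graph is a forest, and $\fp_\mu^++\fp_{\mu'}^-$ is a prime of height $|\mu|+|\mu'|$ contained in $\fp$. This proves \eqref{eq depth}.

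\smallskip
{\it Step 2: $\cM$ is isomorphic to an ideal.}
At an associated prime of $\cM$, the projective dimension equals the height by the Auslander-Buchsbaum formula. So \eqref{eq depth} shows that $\cM$ is torsion-free. It has rank one, and hence $\cM_0=A\subset\cM\subset\operatorname{Frac}A$.

Let $D^\pm$ be the product of the equations $l^\pm$ of all edges. These elements are $W$-invariant, hence central. At a prime of height one, $\cM/\cM_0$ has length one if the prime divides $D^+$, and length zero otherwise. Therefore $\cN=D^+\cM$ is an ideal of $A$ whose zero set has codimension at least two. It is a sub-bimodule of $A$ isomorphic to $\cM$, and it contains $D^+$. The bottom piece of the other filtration is a principal ideal contained in $\cN$. The same count of lengths shows that it is generated by $D^-$. So $D^-\in\cN$.

\smallskip
{\it Step 3: $\cN$ is an intersection of primes of height two.}
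Let $\fp$ be an associated prime of $A/\cN$, of height $c\geq2$. Then $\pd\cN_\fp=c-1$, so $c=2$ by \eqref{eq depth}. Since $\fp$ contains $D^+$ and $D^-$, it is generated by the equation $l^+$ of one edge and the equation $l^-$ of another. It contains no other edge equation. Thus $D^+$ and $D^-$ generate $\fp A_\fp$, and $\cN_\fp=\fp A_\fp$. It follows that $\cN$ is the intersection of a set $\mathcal P$ of primes, each of one of three kinds:
\begin{enumerate}
\item[(a)] the two edges are disjoint;
\item[(b)] $(z_j,x_i,z_{j'})=(t,q_\rho^{1/2}t,q_\rho t)$ with $j\neq j'$;
\item[(c)] $(x_i,z_j,x_{i'})=(t,q_\rho^{1/2}t,q_\rho t)$ with $i\neq i'$.
\end{enumerate}
It remains to show that $\mathcal P$ is the set of wheels.

\smallskip
{\it Step 4: Kind {\rm(a)} does not occur.}
Suppose $\fp\in\mathcal P$ is of kind (a), and let $(a,b)$ be a general point of its zero set. Then $\pi(a)$ and $\pi^-(b)$ are irreducible. By \eqref{eq frob} and \eqref{eq watts},
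\[ \Hom_{G_n}(R_n\pi(a),\pi^-(b))\cong\Hom_A(\cN,\C_{(a,b)}). \]
The right side has dimension at least two, because $\cN_\fp$ needs two generators. This contradicts Theorem \ref{thm mult one}.

\smallskip
{\it Step 5: Kinds {\rm(b)} and {\rm(c)}.}
Fix one of these kinds and a class $\rho$. The corresponding primes, if there are any, form a single $W$-orbit $\mathcal O$. Let $\mathcal O_<$ be the set of wheels in it. Suppose $\fp\in\mathcal P$ does not contain $q_\rho z_i-z_{i+1}$. Then \eqref{eq poly} shows that $s_if\in\fp$ for all $f\in\cN$, so $s_i\fp\in\mathcal P$. The same holds for the $x_i$. These moves connect any two members of $\mathcal O_<$, and they lead from a member of $\mathcal O\setminus\mathcal O_<$ to every member of $\mathcal O$. So $\mathcal P\cap\mathcal O$ is $\emptyset$, $\mathcal O_<$ or $\mathcal O$.

Assume that it is $\emptyset$ or $\mathcal O$. Take a general point $(a,b)$ on a member of $\mathcal O$, and localize at its image in $\operatorname{Spec}A^W$. Only primes in $\mathcal O$ are relevant there, so $\cN$ becomes $W$-stable. Since $W$ acts freely on the orbit of $(a,b)$, the localized ideal is generated by central elements. As a bimodule, it is thus a quotient of a finite direct sum of copies of the localization of $A$. By Proposition \ref{prop gg} we obtain:
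\begin{enumerate}
\item[($*$)] if $\pi$ and $\sigma$ are irreducible with cuspidal supports $a$ and $b$, and $\Hom(R_n\pi,\sigma)\neq0$, then both are generic.
\end{enumerate}

We show that ($*$) is false. There is exactly one cuspidal $\rho'$ in $a$ with $\nu^{1/2}\rho'$ in $b$. Put $d=d_\rho$. For $\pi$ with cuspidal support $a$, only the layers $k=0$ and $k=d$ of \eqref{eq bz} survive localization at $b$. So every irreducible quotient of $\nu^{1/2}\pi^{(m-d)}\times\Gamma_{n-d}$ with cuspidal support $b$ is a quotient of $R_n\pi$. Also $\pi^{(m-d)}$ is a direct sum of distinct cuspidal representations, since $a$ is general.

In kind (b), take $\pi=\pi(a)$, so that $\rho'$ is a summand of $\pi^{(m-d)}$. Here $b$ also contains $\nu^{-1/2}\rho'$. The layer maps onto $\nu^{1/2}\rho'\times\nu^{-1/2}\rho'\times\tau$, where $\tau$ is the product of the other members of $b$. This has a non-generic irreducible quotient.

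In kind (c), $a$ contains $\rho'$ and $\nu\rho'$. Take $\pi=\langle\rho',\nu\rho'\rangle\times\tau$, where the first factor is the non-generic constituent of $\rho'\times\nu\rho'$ and $\tau$ is the product of the other members of $a$. The $d$-th derivative of the first factor is $\rho'$ \cite[3.5]{Ze}. So $\rho'$ is a summand of $\pi^{(m-d)}$, and the layer maps onto the irreducible representation $\pi(b)$. But $\pi$ is not generic.

Both cases contradict ($*$). Hence $\mathcal P\cap\mathcal O=\mathcal O_<$, and $\cN=\cW_{\fs,\ft}$.
\end{proof}

\section{Branching rules for standard representations}

Let $\fm=\Delta_1+\dots+\Delta_k$ be a multisegment. Call an ordering of its segments \emph{admissible} if $\Delta_i$ does not precede $\Delta_j$ for $i<j$. The standard representation $\lambda(\fm)=\St(\Delta_1)\times\dots\times\St(\Delta_k)$ is independent of the admissible ordering, and $\dim\Wh(\lambda(\fm))=1$. The irreducible generic representations are the $\lambda(\fm)$ with pairwise unlinked segments \cite[9.7]{Ze}. Put $\fm^+=\sum\Delta_i^+$.

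In the next two subsections we fix one class and use the notation of Section \ref{s wheel}.

\subsection{Vanishing along segments}
For a multisegment $\fn$, let $r_\Sigma(\fn)$ be the number of its members contained in $\Sigma$, counted with multiplicity. Put
\[ \cI_n(\fn)=\{f\in\cA_n:\ord_\Sigma f\geq r_\Sigma(\fn)\text{ for all }\Sigma\}. \]
For $\mathbf j=(j_1<\dots<j_s)$ with $s=|\Sigma|$, let $\fp_{\Sigma,\mathbf j}$ be the ideal of the locus $(z_{j_1},\dots,z_{j_s})=\Sigma$. Note that $\prod_j(z_j-c)$ has order $1$ along $\Sigma$ if $c\in\Sigma$ and order $0$ otherwise, for every choice of $\mathbf j$.

\begin{lemma}\label{lem ideal}
\begin{enumerate}
\item The zero set of $\cI_n(\fn)$ is the union of the zero sets of the $\fp_{\Lambda,\mathbf j}$ for $\Lambda\in\fn$.
\item If $|\Sigma|\leq n$, some $f\in\cI_n(\fn)$ has $\ord_\Sigma f=r_\Sigma(\fn)$.
\item If any two members of $\fn$ are nested or disjoint, the conditions for $\Sigma\in\fn$ imply all the others. This applies to $\fn=\fm^+$ when the segments of $\fm$ are pairwise unlinked.
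\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition for $(\Sigma,\mathbf j)$, if non-trivial, defines an ideal with radical $\fp_{\Sigma,\mathbf j}$, and then $\Sigma$ contains a member of $\fn$.

(2) Take $f=\prod_{\Lambda\in\fn}\prod_j(z_j-c_\Lambda)$, where $c_\Lambda\in\Lambda$ is chosen outside $\Sigma$ whenever possible.

(3) Given $(\Sigma,\mathbf j)$, the distinct maximal members $\Lambda_1,\dots,\Lambda_u$ of $\fn$ inside $\Sigma$ are disjoint. Substitute $t_i\Lambda_i$ in the corresponding positions, with independent $t_i$. The result is divisible by $\prod(t_i-1)^{r_{\Lambda_i}(\fn)}$, and these exponents add up to $r_\Sigma(\fn)$. Now specialize to $t\Sigma$. The last assertion holds because disjoint unlinked segments are not adjacent.
\end{proof}

\subsection{Evaluation of the wheel ideal}
For a representation $\pi$ in the component with $m$ variables, the inclusion $\cW_{m,n}\subset\cA_{m,n}$ and Proposition \ref{prop gg} give a natural map
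\[ \eta_\pi:\cW_{m,n}\otimes_{\cH_m}\bM(\pi)\longrightarrow\cA_n\otimes\Wh(\pi). \]
For $\pi=\pi(a)$ it is induced by $\ev_a$. Let $\cK_n(\fm)\subset\cA_n$ be its image for $\pi=\lambda(\fm)$. Let $a$ be the concatenation of the segments of $\fm$ in an admissible order. The surjection $\pi(a)\to\lambda(\fm)$ is an isomorphism on $\Wh$, so
\begin{equation}\label{eq K}
\cK_n(\fm)=\ev_a\cW_{m,n}.
\end{equation}
Call an index $p$ \emph{initial} if $a_p$ is the first entry of its segment. Put
\[ N_\fm(z)=\prod_{p\text{ not initial}}(a_p-vz),\qquad N_{\fm,n}=\prod_{j=1}^nN_\fm(z_j). \]

\begin{proposition}\label{prop evaluation}
$\cK_n(\fm)=N_{\fm,n}\,\cI_n(\fm^+)$.
\end{proposition}

\begin{proof}
Let $b_i$ be the first entry of $\Delta_i$, and let $u_i=v^{-1}b_i$ be that of $\Delta_i^+$. Order the segments so that $|b_1|\geq\dots\geq|b_k|$, and so that segments with the same first entry have non-increasing lengths. This ordering is admissible. Write $\ev=\ev_a$.

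\smallskip
{\it Step 1: The inclusion $\subset$.}
Let $f\in\cW_{m,n}$. Substitute $x=(t_1\Delta_1,\dots,t_k\Delta_k)$, with independent $t_i$, and call the result $f^\flat$. Because of the wheels $(x_{p-1},z_j,x_p)$, it is divisible by $t_ia_p-vz_j$ for all $j$ and all non-initial $p$ belonging to $\Delta_i$. Write $f^\flat=N^\flat g$, where $N^\flat$ is the product of all these distinct linear factors.

Now substitute $t\Sigma$ in some positions $\mathbf j$, and suppose $\Delta_i^+\subset\Sigma$. For each $p$ belonging to $\Delta_i$, the numbers $v^{-1}a_p$ and $va_p$ are consecutive entries of $\Sigma$. The wheels $(z_j,x_p,z_{j'})$ therefore show that $f|_{t\Sigma}$ is divisible by $\prod_p(x_p-ta_p)$, the product being over these $p$. Hence $(t_i-t)^{|\Delta_i|}$ divides $f^\flat|_{t\Sigma}$. Exactly $|\Delta_i|-1$ factors of $N^\flat|_{t\Sigma}$ are multiples of $t_i-t$, and no factor is zero. So $t_i-t$ divides $g|_{t\Sigma}$ for every $i$ with $\Delta_i^+\subset\Sigma$. Setting all $t_i=1$ gives $\ev f\in N_{\fm,n}\cI_n(\fm^+)$.

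\smallskip
We prove the reverse inclusion by induction on $n$, the case $n=0$ being trivial. Ideals with index $n-1$ are formed in $z_2,\dots,z_n$. Put $E_i=\prod_{j>i}(z_1-u_j)$, so that $E_k=1$. Let $\fn_i$ be obtained from $\fm^+$ by deleting the first entry of $\Delta_i^+$.

\smallskip
{\it Step 2: If $i\geq1$ and $E_ig\in\cI_n(\fm^+)$, then $g|_{z_1=u_i}\in\cI_{n-1}(\fn_i)$.}
Substitute $t\Sigma'$ in positions not including $1$, and let $r=r_{\Sigma'}(\fm^+)$. Then $g|_{t\Sigma'}=(t-1)^rh(z_1,t)$, where we suppress the other free variables. This is enough unless $r_{\Sigma'}(\fn_i)=r+1$. In that case $\Sigma=(u_i,\Sigma')$ is a segment containing $\Delta_i^+$. It also contains the $e'$ segments $\Delta_j^+$ with $j>i$ and $u_j=u_i$, by our ordering. So $r_\Sigma(\fm^+)\geq r+1+e'$, whereas $E_i(tu_i)$ has order $e'$ at $t=1$. Thus $h(tu_i,t)$ vanishes at $t=1$, that is, $h(u_i,1)=0$. This gives order at least $r+1$, as required.

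\smallskip
{\it Step 3: If $p$ is the initial index of $\Delta_i$, then $N_{\fm,n-1}\cI_{n-1}(\fn_i)\subset\ev(r_p\cW^p)$.}
Let $\fm_i$ be obtained from $\fm$ by deleting the first entry of $\Delta_i$. The inherited ordering is admissible, because an earlier segment starting at $b_i$ contains $\Delta_i$. For $p'<p$ we have $|a_{p'}|\geq|a_p|$, so $a_p\neq qa_{p'}$. Lemma \ref{lem filtration}(2), \eqref{eq K} and induction give
\[ \ev(r_p\cW^p)=\prod_{j>1}(z_j-vb_i)\cdot N_{\fm_i,n-1}\,\cI_{n-1}(\fm_i^+). \]
If $|\Delta_i|\geq2$, then $\fm_i^+=\fn_i$ and $N_\fm(z)=-v(z-vb_i)N_{\fm_i}(z)$, which gives the claim. If $|\Delta_i|=1$, then $N_\fm=N_{\fm_i}$, and $\fn_i$ is $\fm_i^+$ together with the one-term segment $(vb_i)$. Every element of $\cI_{n-1}(\fn_i)$ is then divisible by $\prod_{j>1}(z_j-vb_i)$, with quotient in $\cI_{n-1}(\fm_i^+)$. The claim follows again.

\smallskip
{\it Step 4: If $f=E_ig\in\cI_n(\fm^+)$, then $N_{\fm,n}f\in\cK_n(\fm)$.}
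We use induction on $i$; the case $i=k$ completes the proof. Let $i=0$. The conditions in positions not including $1$ give $g\in\cI_{n-1}(\fm^+)[z_1^{\pm1}]$. Up to a constant, $\ev(\ell_1\cdots\ell_m)=N_\fm(z_1)E_0$. So Lemma \ref{lem filtration}(1) and the induction on $n$ give $N_{\fm,n}f\in\ev\cW^0$.

Let $i\geq1$, and let $p$ be the initial index of $\Delta_i$. By Steps 2 and 3 there is $\Phi=\ell_{p+1}\cdots\ell_m\Psi\in\cW^p$ with
\[ (\ev\Psi)|_{z_1=u_i}=N_{\fm,n-1}\,g|_{z_1=u_i}. \]
By Step 1, $\ev\Phi=N_{\fm,n}f'$ with $f'\in\cI_n(\fm^+)$. Let $N'(z_1)$ be the product of the factors of $N_\fm(z_1)$ with index less than $p$. Cancelling the other factors of $N_\fm(z_1)$, we find that
\[ N'(z_1)\,N_{\fm,n-1}\,f'=\gamma\,E_i\ev\Psi\qquad\text{for some }\gamma\in\C^\times. \]
The roots of $N'$ have absolute value greater than $|u_j|$ for all $j\geq i$. Hence $f'=E_ig'$, and $g|_{z_1=u_i}=\gamma'g'|_{z_1=u_i}$ for a constant $\gamma'$. Then $f-\gamma'f'$ lies in $\cI_n(\fm^+)$ and is divisible by $E_{i-1}$. The induction on $i$ applies to it, and the claim for $f$ follows.
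\end{proof}

\subsection{The restriction}
We return to arbitrary components. Let $\fm_\rho$ be the part of $\fm$ of class $\rho$, and put $\cI_\ft(\fm^+)=\bigotimes_\rho\cI_{n_\rho}(\fm_\rho^+)$. This is the ideal in Theorem \ref{intro standard}.

\begin{theorem}\label{thm standard}
Let $\lambda(\fm)$ be a standard representation of $G_m$, and let $\ft$ be a component of $G_n$ with $n<m$. Then $\cI_\ft(\fm^+)$ is a submodule of the polynomial module, and
\[ \bM_\ft(R_n\lambda(\fm))\cong\cI_\ft(\fm^+). \]
If $\lambda(\fm)$ is irreducible and generic, this ideal is defined by the conditions for $\Sigma\in\fm^+$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm bimodule} we have natural maps $\eta_\pi:\bM_\ft(R_n\pi)\to\cA_\ft\otimes\Wh(\pi)$. Apply Proposition \ref{prop evaluation} to each class. It shows that the image of $\eta_{\lambda(\fm)}$ is $\cI_\ft(\fm^+)$ multiplied by a non-zero central element.

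Every standard representation embeds in a standard representation whose segments all have length one \cite[Section 2]{Ch21}. The latter is a principal series $\pi(a)$, where $a$ satisfies the hypothesis of Lemma \ref{lem injective} in each class. So $\eta_{\pi(a)}$ is injective. Since $\bM_\ft R_n$ is exact and $\eta$ is natural, $\eta_{\lambda(\fm)}$ is injective too. The last assertion is Lemma \ref{lem ideal}(3).
\end{proof}

\begin{example}
Let $\pi$ be an irreducible generic representation of $G_3$. For an unramified character with coordinate $c$, let $k_c$ be its multiplicity among the segments of $\pi$ of length one. The Iwahori component of $\pi|_{G_2}$ is
\[ \bigcap_c\bigl(z_2-qz_1,\ (z_1-q^{-1/2}c)^{k_c}\bigr)\subset\C[z_1^{\pm1},z_2^{\pm1}]. \]
\end{example}

\section{Locally nice representations and projective dimension}

\subsection{Locally nice representations}
Let $\fc$ be a cuspidal support in the component $\ft$ of $G_n$, and let $\cJ\subset\cZ_\ft$ be its maximal ideal.

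\begin{corollary}\label{cor nice}
For a standard representation $\pi=\lambda(\fm)$ of $G_m$, the following are equivalent:
\begin{enumerate}
\item $\fc$ contains no member of $\fm^+$;
\item $\bM_\ft(R_n\pi)_\cJ$ is isomorphic to the localized polynomial module $(\cA_\ft)_\cJ$;
\item $\bM_\ft(R_n\pi)_\cJ$ is projective;
\item every irreducible quotient of $R_n\pi$ with cuspidal support $\fc$ is generic.
\end{enumerate}
The $\ft$-component of $R_n\pi$ is projective if and only if $n_\rho\leq|\Delta|$ for all $\rho$ and all $\Delta\in\fm_\rho$.
\end{corollary}

\begin{proof}
Let $\cI=\cI_\ft(\fm^+)$. By Lemma \ref{lem ideal}(1), its zero set has codimension at least two, and (1) says that $\cI_\cJ$ is the unit ideal. So (1) implies (2), which implies (3) and (4). Under (3), $\cI_\cJ$ is a projective ideal of $(\cA_\ft)_\cJ$, hence the unit ideal.

Assume (4). As in \cite{CS16}, Nakayama's lemma shows that $\cI_\cJ$ is generated by its sign-isotypic vectors: the quotient by the submodule they generate has no irreducible quotient. By \eqref{eq poly} these vectors are $W_\ft$-invariant. So the zero set of $\cI$ contains either all orderings of $\fc$ or none. By Lemma \ref{lem ideal}(1), it does not contain an ordering in which the absolute values in each class are non-increasing. This gives (1). The last assertion follows by varying $\fc$.
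\end{proof}

\begin{corollary}
For standard representations of $G_m$, we have $R_n\lambda(\fm)\cong R_n\lambda(\fm')$ if and only if $\fm$ and $\fm'$ contain with the same multiplicity each segment $\Delta$, of class $\rho$, that satisfies $(|\Delta|+1)d_\rho\leq n$.
\end{corollary}

\begin{proof}
The other segments play no role in any $\cI_\ft$, so the condition is sufficient. Conversely, two ideals whose zero sets have codimension at least two are isomorphic only if they are equal. Choose $\ft$ with $n_\rho=\lfloor n/d_\rho\rfloor$. By Lemma \ref{lem ideal}(2), the ideal $\cI_\ft(\fm^+)$ determines $r_\Sigma(\fm_\rho^+)$ for $|\Sigma|\leq n_\rho$. These numbers determine the required multiplicities, by induction on the length.
\end{proof}

\subsection{Projective dimension}
In the next lemma there is one class $\rho$, and $n$ is the number of variables. Suppose that the segments of $\fm$ are pairwise unlinked, and that $\Delta\in\fm$ contains all the others. Let $\widetilde\Delta$ be $\Delta$ with one entry added at the beginning, and put
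\[ \fm'=\fm-\Delta,\qquad\widetilde\fm=\fm'+\widetilde\Delta,\qquad\Lambda=\Delta^+=\nu^{1/2}\widetilde\Delta,\qquad s=|\Lambda|. \]

\begin{lemma}\label{lem sequence}
If $s\leq n$, there is an exact sequence of $\cH_n$-modules
\[ 0\to\cI_n(\fm^+)\to\cI_n(\widetilde\fm^+)\to Q\to0,\qquad Q=\cH_n\otimes_{\cH_s\otimes\cH_{n-s}}\bigl(\bM(\St(\Lambda))\boxtimes\cI_{n-s}(\fm'^+)\bigr). \]
\end{lemma}

\begin{proof}
Let $d=d_\rho$, and let $\kappa$ be a cuspidal representation of large degree. Put $\pi'=\lambda(\fm')\times\kappa$ and $\pi=\St(\widetilde\Delta)\times\pi'$. Both are irreducible and generic. By \cite[4.13(a),(b)]{BZ}, the closed orbit of the mirabolic subgroup gives a surjection
\[ R_{nd}\,\pi\longrightarrow\nu^{1/2}\St(\widetilde\Delta)\times R_{(n-s)d}\,\pi'. \]
By Theorem \ref{thm standard}, it yields a surjection of $M=\cI_n(\widetilde\fm^+)$ onto $Q$. We must show that its kernel equals that of $M\to Q'=M/\cI_n(\fm^+)$.

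Let $k$ be the number of segments of $\fm$. By Lemma \ref{lem ideal}(3), $\cI_n(\fm^+)$ consists of the $f\in M$ with $\ord_\Lambda f\geq k$, while every $f\in M$ has $\ord_\Lambda f\geq k-1$. Taking the coefficients of $(t-1)^{k-1}$ embeds $Q'$, as an $\cA_n$-module, in $\bigoplus_{\mathbf j}\cA_n/\fp_{\Lambda,\mathbf j}$. Moreover $Q'\neq0$ by Lemma \ref{lem ideal}(2). Let $V$ be the irreducible variety of cuspidal supports that contain $\Lambda$. Then $Q$ and $Q'$ are finitely generated torsion-free $\C[V]$-modules.

At a general point of $V$, the fibre of $Q$ is the module of an irreducible representation $\sigma=\St(\Lambda)\times\tau$, where $\tau$ is a principal series. It has dimension $n!/s!$. The fibre of $Q'$ is non-zero, has dimension at most $n!/s!$, and each of its weights contains $\Lambda$ as a subsequence. Among the irreducible representations with this cuspidal support, only $\sigma$ has such weights. So this fibre is also the module of $\sigma$. By Theorem \ref{thm mult one}, the maps from $M$ to the two fibres have the same kernel. An element of a finitely generated torsion-free $\C[V]$-module that vanishes in the general fibres is zero. The two kernels therefore agree.
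\end{proof}

For a multisegment $\fm=\sum\Delta_i$, let $p(\fm,\fc)$ be the maximum in Theorem \ref{intro pd}.

\begin{theorem}\label{thm pd}
Let $\pi=\lambda(\fm)$ be an irreducible generic representation of $G_m$. The projective dimension of $\bM_\ft(R_n\pi)_\cJ$ is $p(\fm,\fc)$. Equivalently, $p(\fm,\fc)$ is the largest $d$ such that $\Ext^d_{G_n}(R_n\pi,\sigma)\neq0$ for some irreducible $\sigma$ with cuspidal support $\fc$.
\end{theorem}

\begin{proof}
{\it Step 1: Passage to commutative algebra.}
A finitely generated $(\cH_\ft)_\cJ$-module $M\neq0$ has finite projective dimension $d$, and $\Ext^d(M,\sigma)\neq0$ for some simple $\sigma$. The functor $\Ext^d(M,-)$ is right exact, and $\sigma$ is a quotient of a principal series. By \eqref{eq frob}, the projective dimension of $M$ over $(\cA_\ft)_\cJ$ is at least $d$. It is at most $d$ because $\cH_\ft$ is free over $\cA_\ft$. By the Auslander-Buchsbaum formula, $d$ is therefore the number of variables minus the depth of $M$ over $(\cZ_\ft)_\cJ$. We compute it for $\cI_\ft(\fm^+)_\cJ$, by induction on the number of segments. The case $\fm=\emptyset$ is trivial.

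\smallskip
{\it Step 2: Reduction to one maximal segment.}
Localize at an ordering $a$ of $\fc$. By Lemma \ref{lem ideal}(3), only the conditions for pairs $(\Lambda,\mathbf j)$ with $\Lambda\in\fm^+$ and $(a_{j_1},\dots,a_{j_s})=\Lambda$ remain. Each involves only the variables indexed by $\mathbf j$. The distinct maximal members of $\fm^+$ are disjoint. So locally the ideal is a tensor product of ideals of the same form in disjoint sets of variables, one for each maximal member, and the remaining variables do not occur. Projective dimension is additive in such a product, and so is $p(\fm,\fc)$.

We may thus assume that we are in the situation preceding Lemma \ref{lem sequence}, and that every entry of $\fc$ belongs to $\Lambda$. If $\fc$ does not contain $\Lambda$, then replacing $\fm$ by $\fm'$ changes neither the localized ideal nor $p(\fm,\fc)$. So assume $\Lambda\leq\fc$.

\smallskip
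{\it Step 3: The recursion.}
Put $d=|\Delta|+p(\fm',\fc-\Lambda)$. We claim that $p(\fm',\fc)\leq d$. Take a subfamily of $\fm'^+$ whose sum is at most $\fc$, and remove one copy of each of its maximal members. These are disjoint subsegments of $\Lambda$, so together they contribute at most $|\Delta|$ to the quantity being maximized. The sum of the remaining members is at most $\fc-\Lambda$. This proves the claim. Considering separately the subfamilies that use $\Delta$ and those that do not, we obtain $p(\fm,\fc)=d$.

Now localize the sequence of Lemma \ref{lem sequence} at $\cJ$. Since $\fc$ does not contain $\widetilde\Delta^+$, the middle term becomes $\cI_n(\fm'^+)_\cJ$. By induction, its projective dimension is $p(\fm',\fc)\leq d$. As a module over the center, $Q$ is a direct sum of copies of $\bM(\St(\Lambda))\otimes\cI_{n-s}(\fm'^+)$. By induction, its depth at $\cJ$ is $n-s-p(\fm',\fc-\Lambda)$. Hence
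\[ \pd Q_\cJ=s+p(\fm',\fc-\Lambda)=d+1. \]
This exceeds the projective dimension of the middle term, so $\cI_n(\fm^+)_\cJ$ has projective dimension exactly $d$.
\end{proof}

\begin{thebibliography}{JPSS}
\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis and G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).
\bibitem[BS]{BS} P. Baki\'c and G. Savin, \emph{The Gelfand-Graev representation of $SO(2n+1)$ in terms of Hecke algebras}, arXiv:2011.02456.
\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup. 10 (1977).
\bibitem[BH]{BH} C. J. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003).
\bibitem[Ch21]{Ch21} K. Y. Chan, \emph{Homological branching law for $(GL_{n+1}(F),GL_n(F))$: projectivity and indecomposability}, Invent. Math. 225 (2021).
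\bibitem[Ch22]{Ch22} K. Y. Chan, \emph{Quotient branching law for $p$-adic $(GL_{n+1},GL_n)$ I: generalized Gan-Gross-Prasad relevant pairs}, preprint, 2022.
\bibitem[Ch23]{Ch23} K. Y. Chan, \emph{Ext-multiplicity theorem for standard representations of $(GL_{n+1},GL_n)$}, Math. Z. 303 (2023).
\bibitem[CS16]{CS16} K. Y. Chan and G. Savin, \emph{Bernstein-Zelevinsky derivatives, branching rules and Hecke algebras}, arXiv:1605.05130.
\bibitem[CS19]{CS19} K. Y. Chan and G. Savin, \emph{Bernstein-Zelevinsky derivatives: a Hecke algebra approach}, Int. Math. Res. Not. (2019).
\bibitem[CS21]{CS21} K. Y. Chan and G. Savin, \emph{A vanishing Ext-branching theorem for $(GL_{n+1}(F),GL_n(F))$}, Duke Math. J. 170 (2021).
\bibitem[ChS]{ChS} F. Chen and B. Sun, \emph{Uniqueness of Rankin-Selberg periods}, Int. Math. Res. Not. (2015); arXiv:1311.5321.
\bibitem[FO]{FO} B. Feigin and A. Odesskii, \emph{Quantized moduli spaces of the bundles on the elliptic curve and their applications}, in Integrable structures of exactly solvable two-dimensional models of quantum field theory, Kluwer, 2001.
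\bibitem[FGT]{FGT} M. Finkelberg, V. Ginzburg and R. Travkin, \emph{Mirabolic affine Grassmannian and character sheaves}, Selecta Math. 14 (2009).
\bibitem[He]{He} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).
\bibitem[JPSS]{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin-Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[Ka]{Ka} M. Kasatani, \emph{Subrepresentations in the polynomial representation of the double affine Hecke algebra of type $GL_n$ at $t^{k+1}q^{r-1}=1$}, Int. Math. Res. Not. (2005).
\bibitem[Luo]{Luo} Y. Luo, \emph{Iwahori component of the Gelfand-Graev representation for reductive groups}, arXiv:2607.17163.
\bibitem[Ne]{Ne} A. Negu\c t, \emph{The shuffle algebra revisited}, Int. Math. Res. Not. (2014).
\bibitem[OS]{OS} E. Opdam and M. Solleveld, \emph{Hermitian duals and generic representations for affine Hecke algebras}, arXiv:2309.04829.
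\bibitem[Pr]{Pr} D. Prasad, \emph{Homological aspects of branching laws}, arXiv:2302.03492.
\bibitem[Ro]{Ro} A. Roche, \emph{Parabolic induction and the Bernstein decomposition}, Compositio Math. 134 (2002).
\bibitem[Sh]{Sh} G. Shtotland, \emph{Relative Kazhdan-Lusztig isomorphism for $GL_{2n}/Sp_{2n}$}, arXiv:2601.22846.
\bibitem[Ze]{Ze} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup. 13 (1980).
\end{thebibliography}
\end{document}
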